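\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\cost}{cost}

\title{A $25/18$-Approximation for Graphic Multi-Depot TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graphic Multi-Depot TSP asks for a shortest collection of closed walks in an unweighted graph that start at depots and together visit all other vertices. Dahlmeier, Luqu\'e, Pabst and Vargas Koch recently gave a $3/2$-approximation for any number of depots and asked for a better ratio on arbitrary graphs. We give a deterministic polynomial-time algorithm with ratio $25/18<1.3889$. This is also below $89/64$, the best published ratio for a single depot. The ratio improves to $4/3$ if, after the depots are deleted, no block has a vertex of degree two. The algorithm uses weighted matching to compute an Eulerian edge set, which fixes the edges used at the depots. It then connects this set by ears, chosen so that the extra cost of each ear is recovered on one of the pieces it passes through.
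\end{abstract}

\section{Introduction}

In Graphic TSP, one looks for a shortest closed walk through all vertices of an unweighted graph. This paper concerns the version with several vehicles, each of which has to return to the depot where it started.

\medskip
\noindent\textsc{Graphic Multi-Depot TSP}
\begin{description}
\item[Input:] A connected simple graph $G=(V,E)$ and a nonempty set $D\subseteq V$ of depots.
\item[Find:] A smallest multi-edge set in which all degrees are even and every vertex is connected to a depot.
\end{description}

We write $\OPT$ for the optimum value. The problem does not reduce to Graphic TSP by contracting $D$, because the degree must be even at each depot separately. In general metrics, the natural extension of the Christofides--Serdyukov algorithm has ratio $2-1/|D|$ \cite{XXR}, and Zhao, Liu and Xiao \cite{ZLX} obtained $1+1/\sqrt2$. For graphic instances, Deppert, Kaul and Mnich \cite{DKM} reached $3/2$ in time exponential in $|D|$. Dahlmeier, Luqu\'e, Pabst and Vargas Koch \cite{DLPV} achieved $3/2$ in polynomial time, and $4/3$ on subcubic graphs. They left open whether $3/2$ can be beaten on all graphs. Table~\ref{tab} lists these results.

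\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
Instances & Reference & Ratio & Running time\\
\midrule
metric & Xu, Xu, Rodrigues \cite{XXR} & $2-1/|D|$ & polynomial\\
metric & Zhao, Liu, Xiao \cite{ZLX} & $1+1/\sqrt2$ & polynomial\\
graphic, one depot & Gupta, Sohrabi, Tun\c{c}el \cite{GST} & $89/64$ & polynomial\\
graphic, subcubic & Dahlmeier et al.\ \cite{DLPV} & $4/3$ & polynomial\\
\midrule
graphic & Deppert, Kaul, Mnich \cite{DKM} & $3/2$ & $2^{|D|}|V|^{O(1)}$\\
graphic & Dahlmeier et al.\ \cite{DLPV} & $3/2$ & polynomial\\
graphic & \textbf{This paper} & $\mathbf{25/18}$ & \textbf{polynomial}\\
\bottomrule
\end{tabular}
\caption{Approximation ratios for Multi-Depot TSP.}\label{tab}
\end{table}

Our main result answers this question.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm for Graphic Multi-Depot TSP that returns a solution of size at most
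\[
\frac43\,\OPT+\frac1{18}\,|V\setminus D|\;\le\;\frac{25}{18}\,\OPT .
\]
\end{theorem}

The idea is to start from an Eulerian edge set $S$ and to connect it inside each block of $G-D$ separately. Only the depot edges of $S$ are used in this step. We grow an ear decomposition whose ears run through entire components of $S$ within the block. In the removable pairing framework of M\"omke and Svensson \cite{MS}, an ear costs $4/3$ per new vertex and $2/3$ in addition. We recover the additional $2/3$ on a component of $S$ that lies on the ear. For example, it is enough to enter and leave an even cycle at distinct vertices that are not antipodal, or to start a later ear at a third vertex of the cycle. The main obstacle is a family of \emph{bad} cycles, which meet the rest of their block in only two vertices. We therefore choose $S$ by a matching computation in which bad cycles are penalized.

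An optimal solution may follow all but one edge of a bad cycle, and then it pays part of the penalty too. Such penalties are the only source of the term $|V\setminus D|/18$. We have not been able to remove this term, so we do not prove the ratio $4/3$ for all graphs. We do obtain it when there is no cycle to penalize.

\begin{theorem}\label{thm:43}
The same algorithm is a $4/3$-approximation on all instances in which no block of $G-D$ has a vertex whose degree in that block is two. This includes all instances in which the components of $G-D$ are $3$-connected.
\end{theorem}

\subsection{Related Work}

For Graphic TSP, M\"omke and Svensson \cite{MS} obtained the ratio $1.461$. It was lowered to $13/9$ by Mucha \cite{Mucha}, to $7/5$ by Seb\H{o} and Vygen \cite{SV}, and recently to $89/64$ by Gupta, Sohrabi and Tun\c{c}el \cite{GST}, who use $b$-matchings to optimize over removable stars. These guarantees hold relative to the subtour relaxation, whereas ours is relative to $\OPT$. See \cite{TV} for background.

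Several of our tools come from earlier work. Lemma~\ref{lem:sample} is the argument of \cite{MS}. Placing a removable pair at a vertex where a later ear is attached is an idea of \cite{SV}. Completing a set of cycles to a tour is the standard approach on cubic and subcubic graphs \cite{BSSS,WYY}, and \cite{DLPV} applies it to subcubic instances with many depots. Computing a minimum cover first and then gluing its components along cycles is also familiar from $2$-edge-connected spanning subgraphs \cite{GGJ}.

\section{Completing an Even Set}\label{sec:complete}

The vertices in $N=V\setminus D$ are called \emph{clients}, and $n=|N|$. A multi-edge set $F$ is \emph{even} if all its degrees are even. In this case we put
\[
\cost(F)=|F|+2\cdot(\text{number of components of $(V,F)$ without a depot}).
\]
If $G$ is connected, adding doubled edges turns $F$ into a feasible solution of size $\cost(F)$. In this section we show how to get from an even set $S\subseteq E$ to an even multi-edge set of small cost. For this, $G$ need not be connected.

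\subsection{Pieces and Bad Cycles}

Fix a \emph{top vertex} in each component of $G[N]$. A \emph{block} is a maximal $2$-connected subgraph or a bridge of $G[N]$. Let $r_B$ be the vertex of the block $B$ that is closest to the top vertex. Every client $v$ other than a top vertex lies in exactly one block $B$ with $v\ne r_B$, its \emph{home block}.

Let $S\subseteq E$ be even. The \emph{pieces} of $B$ are the components of $(V(B),S\cap E(B))$. The \emph{root piece} is the one containing $r_B$. There are four kinds of pieces.
\begin{itemize}
\item A \emph{point} is a single vertex.
\item A \emph{pass} is a piece that has vertices of odd degree.
\item A \emph{cycle} is a piece in which all degrees are two.
\item A \emph{knot} is any other piece.
\end{itemize}
Cycles and knots are called \emph{closed}. A knot is a \emph{cactus} if each of its maximal $2$-connected subgraphs is a cycle. A \emph{kite} is a cactus made of one triangle and one longer cycle. Its \emph{tips} are the two vertices that lie only on the triangle.

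Let $S^\circ$ be $S$ without the edges of closed pieces. This set is even. Each of its nontrivial components contains a depot, because an even subgraph of $G[N]$ is even within every block. A client is
\begin{itemize}
\item \emph{anchored} if it is incident to $S^\circ$;
\item \emph{single} if it is a top vertex or a point of its home block;
\item \emph{lonely} if it is single and not anchored.
\end{itemize}
A \emph{twig} is an edge of a $2$-connected block $B$ whose ends are both lonely and different from $r_B$. A \emph{contact} of a subgraph $P$ of $B$ is a vertex of $P$ with a neighbor in $V(B)\setminus V(P)$.

\begin{definition}[bad cycle]
Let $C$ be a cycle in a block $B$ that avoids $r_B$ and has exactly two contacts $z,u$, its \emph{poles}. They divide $C$ into two paths, its \emph{sides}, of lengths $d\le d'$. The edge $zu$ is never counted as a chord. A chord is \emph{short} if its ends have distance two on a side. We call $C$ \emph{bad} if
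\begin{enumerate}[(i)]
\item $d'\le d+1$ and $C$ has no chord, or
\item $d'=d+1$, all chords are short chords of the longer side, and one of the following holds: there is exactly one chord; $d'=3$; or $d'=4$ and there are exactly two chords, which meet in the middle vertex.
\end{enumerate}
\end{definition}

The \emph{defect} $\pi(P)$ of a piece $P$ is
\begin{itemize}
\item $1$ if $P$ is a bad cycle of even length, or a non-root knot that is not a cactus;
\item $\frac12$ if $P$ is a bad cycle of odd length, a triangle that is a whole block, or a non-root kite in which neither tip is a contact;
\item $0$ otherwise.
\end{itemize}
Let $\pi(S)$ be the sum of all defects. Let $\ell$ be the number of lonely clients, $a$ the number of anchored single clients that are not top vertices, and $\rho$ the number of closed root pieces. For a set $M$ of disjoint twigs, define
\[
\Psi(S,M)=n+|S|+2\ell+a-\rho-|M| .
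\]

\begin{theorem}\label{thm:complete}
Given $S$ and $M$, one can compute in polynomial time an even multi-edge set $F$ with $\cost(F)\le\frac23\bigl(\Psi(S,M)+\pi(S)\bigr)$.
\end{theorem}

\subsection{Random Even Sets}

Let $K$ be a multigraph. A \emph{pair} with \emph{center} $v$ consists of two non-bridge edges at $v$ such that some cycle of $K$ contains exactly one of them.

\begin{lemma}[see \cite{MS}]\label{lem:sample}
Suppose we are given a family of pairs in which pairs with the same center are disjoint. In polynomial time one can compute an explicit distribution over even sets $Z\subseteq E(K)$ such that every non-bridge edge lies in $Z$ with probability $2/3$, and $Z$ always meets every pair of the family.
\end{lemma}

\begin{proof}
For each pair, detach its two edges from the center, attach them to a new vertex, and join the new vertex to the center. Even sets of $K$ extend uniquely to even sets of the new graph. So no new edge is a bridge, and no old edge becomes one. Delete the bridges and call the result $K'$. In a bridgeless graph $K'$, the all-$\frac13$ vector is a convex combination of $T$-joins, where $T$ is the set of odd-degree vertices; see \cite[Appendix A]{DLPV}. Such a combination can be computed in polynomial time \cite{GLS}. The complements of these joins are even and have marginals $2/3$. A new vertex has degree $0$ or $2$ in them and expected degree $2$. Hence its degree is always $2$, and its pair is met.
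\end{proof}

From now on, the \emph{price} of a random multi-edge set is $3/2$ times its expected size. A non-bridge edge of $K$ thus has price $1$. To \emph{secure} an edge means to add two copies of it whenever it is not in $Z$. A secured edge has price $2$, or $3$ if it is a bridge.

Below, $K$ will be built from edges of $G$ and will contain every piece. To \emph{connect} a subgraph $P$ of a piece means to declare some pairs within $E(P)$, and to replace $Z\cap E(P)$ by a connected spanning multi-edge set of $G[V(P)]$ with the same odd-degree vertices. A vertex of a cycle $C$ is \emph{active} if its two edges on $C$ form a pair. At any other vertex, $Z$ contains both of these edges or neither. We call $C$ active if it has an active vertex.

\begin{lemma}\label{lem:cycle}
A cycle $C$ of length $k$ can be connected at a price of at most
\begin{enumerate}[(a)]
\item $3k/2$ if it is inactive, and $2k-2$ if it is active;
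\item $2k-2-(k/2-d)$ if it has exactly two active vertices, at distance $d$ on $C$;
\item $2k-3$ if it has exactly three active vertices; here $Z$ always misses exactly one of the three arcs between them;
\item $2k-3+\pi(C)$ if it is a non-root piece with exactly two contacts, and these are its active vertices.
\end{enumerate}
In particular, the price $2k-2$ is achievable whenever $k\ge4$. For a triangle we get $2k-\frac52$ if it is active and $2k-\frac32$ otherwise.
\end{lemma}

\begin{proof}
(a) If $C$ is inactive, always use $C$ itself. Otherwise declare the pair at one active vertex and secure the other $k-2$ edges.

(c) Declare all three pairs. Then at most one arc is missing. Each arc is missing with probability $1/3$, so exactly one is. Double all edges of that arc except one. The expected size is $k+k/3-2$.

(b) Let $z,u$ be the active vertices and declare the pair at $z$. With probability $1/3$ we have $E(C)\subseteq Z$ and keep it. Otherwise $Z\cap E(C)$ is a $z$-$u$-path. Suppose that $G[V(C)]$ contains a $z$-$u$-path of length $m_0$ and cycles of lengths $m_1,m_2,\dots$, all edge-disjoint, whose union contains no further cycle. Put $\lambda=m_0+\sum_{i\ge1}(m_i-2)$. Doubled edges complete this union to a connected spanning set of size $2k-2-\lambda$. Using it, we get the price
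\[
2k-2-(\lambda-k/2).
\]
The longer arc alone gives $\lambda=k-d$, which proves (b).

(d) By (b), we may assume that $d'\le d+1$ and that $C$ is not bad. It suffices to find $\lambda\ge d'+1$. A chord between inner vertices of different sides lies on two $z$-$u$-paths of total length $k+2$, and the longer one has length at least $d'+1$. A chord within a side of length $d$ closes a cycle that contains at most one pole; we combine this cycle with the other side.

In the remaining case, $d'=d+1$ and all chords belong to the longer side. We use the shorter side as the path and need $\sum_{i\ge1}(m_i-2)\ge2$. A chord that is not short provides this. Otherwise, since $C$ is not bad, there are two short chords whose triangles are vertex-disjoint or together miss a pole. They yield two edge-disjoint triangles or a $4$-cycle, as required.
\end{proof}

For a closed piece $P$, write $b(P)=|V(P)|+|E(P)|$.

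\begin{lemma}\label{lem:knot}
Every knot $P$ can be connected at price $b(P)-2$. A cactus with an active cycle can be connected at price $b(P)-3$, unless it is a kite with an inactive triangle. In that case the price is at most $b(P)-\frac52$.
\end{lemma}

\begin{proof}
If $P$ is not a cactus, one of its maximal $2$-connected subgraphs $Q$ has a vertex $w$ of degree at least three in $Q$. Any two edges $e,e'$ of $Q$ at $w$ form a pair, since $e$ lies on a cycle with a third edge at $w$. Declare this pair. Take a spanning tree of $P$ in which $e$ is the only edge of $Q$ at $w$, and secure all its edges except $e$. Either edge of the pair completes the secured edges to a spanning tree. The price is $|E(P)|+|V(P)|-2$.

In a cactus, connect each cycle separately. Give a cycle the score $\frac32$ if it is an active triangle, $\frac12$ if it is an inactive triangle, and $1$ otherwise. A cactus with $j$ cycles has $|V(P)|=|E(P)|-j+1$. So by Lemma~\ref{lem:cycle}, the price is at most $b(P)-1$ minus the total score. The claims follow from $j\ge2$.
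\end{proof}

\subsection{Ears and Their Surplus}

If two non-root triangles of a block are joined by two disjoint edges, exchange two edges to merge them into a $6$-cycle. This cycle has at least two chords, at most one of which joins poles, so it is not bad. Hence $\Psi+\pi$ does not increase, and we may assume:
\begin{equation}\label{eq:tri}
\text{no two non-root triangle pieces of a block are joined by two disjoint edges.}
\end{equation}
For the rest of this section, each twig in $M$ is regarded as one piece in place of its two points.

In every $2$-connected block $B$ we grow a connected subgraph $K_B$ with vertex set $X$, starting from the root piece. If that piece is a point, we first subdivide an edge at $r_B$ and add the new vertex and its edge to $r_B$ to $K_B$. This edge is contracted again at the end. Thus $|X|\ge2$ throughout.

An \emph{ear} is a sequence $e_0,P_1,e_1,\dots,P_m,e_m$ with $m\ge1$. Here the $P_i$ are distinct pieces outside $X$, the edge $e_i$ joins $P_i$ to $P_{i+1}$ for $0<i<m$, and $e_0$ and $e_m$ join $P_1$ and $P_m$ to two \emph{distinct} vertices of $X$. The ends of $e_{i-1}$ and $e_i$ in $P_i$ are the \emph{ports} of $P_i$. One piece of the ear is \emph{marked}, and its two ports must be distinct unless it is a point. The marked piece \emph{owns} both of its ear edges. Every other piece owns the ear edge that leads away from the marked piece. We add ears, with all edges of their pieces, until $X=V(B)$.

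A marked cycle may also own a third edge, which leads from a non-port vertex $w$ to $X$ or to another piece of its ear. We call it a \emph{tripod}. We require that, in the final graph $K_B$, both $w$ and at least one port have degree three, and all other non-port vertices of the cycle have degree two.

If $B$ is a bridge outside $S$ whose vertex other than $r_B$ is lonely, we put $K_B=B$ and secure this edge. Other bridges need no graph $K_B$.

Now form $K$ from disjoint copies of $(V,S^\circ)$ and of all graphs $K_B$. Identify every pass and every anchored non-root point of $K_B$ with its copy in $(V,S^\circ)$, and make no other identification. In particular, a vertex of a closed piece has the same degree in $K$ as in $K_B$. Owned edges and edges of $S$ are not bridges of $K$. If a cycle piece has distinct ports, both are active. Likewise, a cactus with distinct ports has an active cycle.

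Let $Y$ be the set of anchored clients that are single or lie on a pass of their home block. For $v\in Y$, let $f_v$ be the first edge of a shortest path in $S^\circ$ from $v$ to $D$. These edges are distinct. We secure all of them, which makes the price of $S^\circ$ equal to $|S^\circ|+|Y|$. Since $S^\circ$ is even, $f_v$ forms a pair with any ear edge $e$ at $v$. To \emph{pair off} $e$ at $v$ means to declare this pair and to leave $f_v$ unsecured. The saving on $f_v$ equals the price of $e$, so we count such an edge at price $0$.

We give each non-root piece $P$ a \emph{budget}:
\begin{center}
\begin{tabular}{lccccc}
\toprule
piece & pass & anchored point & lonely point & twig & closed\\
budget & $0$ & $1$ & $3$ & $5$ & $b(P)+\pi(P)$\\
\bottomrule
\end{tabular}
\end{center}
Its \emph{surplus} is its budget minus the price of the edges it owns, and, for a twig or a closed piece, minus the price spent inside it.

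\begin{lemma}\label{lem:surplus}
The pieces on ears can be treated so that every vertex of a lonely point, twig or closed piece is always connected to the far end of an edge owned by its piece, and the following holds.
\begin{enumerate}[(a)]
\item An unmarked triangle has surplus at least $\frac12$ if it is active, and at least $-\frac12$ otherwise. All other unmarked pieces have nonnegative surplus.
\item A marked piece has nonnegative surplus unless it is
\begin{enumerate}[(E1)]
\item an even cycle with at least three contacts whose only active vertices are two antipodal ports;
\item a kite with an inactive triangle and a tip that is a contact; or
\item an odd cycle with at least three contacts whose only active vertices are its ports.
\end{enumerate}
In case (E3), the surplus is at least $-\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A pass or an anchored point pairs off its edge. Every other piece secures its edge, at price $2$. A twig also secures its own edge, at price at most $3$. A closed piece is connected by Lemma~\ref{lem:cycle} or~\ref{lem:knot}.

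(b) A pass pairs off both edges, which is possible because its ports are distinct.

A tripod of length $k$ has exactly three active vertices. We use Lemma~\ref{lem:cycle}(c) and secure none of the three owned edges. The total price is $2k$. One end of the missing arc has degree three in $K$, so the owned edge at this end is in $Z$.

Next consider any other cycle with ports $v,u$ and a third active vertex $w$. Declare the pair at $w$. At $v$, declare the pair formed by the ear edge and the first edge of the $v$-$u$-arc that avoids $w$. Secure the other $k-3$ cycle edges and the ear edge at $u$. The secured cycle edges form a path through $u$ and a path through $v$, which together cover all vertices but $w$. The pair at $v$ attaches the second path, and the pair at $w$ attaches $w$. The price is $2(k-3)+3+1+2=2k$.

Every remaining piece is treated as in (a) and pays $1$ for its second edge. This fits the budget of a point. It also fits that of a twig, whose edge is now not a bridge. A closed piece has nonnegative surplus if it can be connected at price $b(P)-3+\pi(P)$. Lemma~\ref{lem:cycle}(b),(d) and Lemma~\ref{lem:knot} give this outside (E1)--(E3). The bound for (E3) follows from Lemma~\ref{lem:cycle}(b).
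\end{proof}

\subsection{Choosing the Ears}

\begin{lemma}\label{lem:ears}
In every $2$-connected block, the ears can be chosen in polynomial time so that the total surplus is nonnegative.
\end{lemma}

\begin{proof}
We maintain a set of \emph{tasks}. A task is an edge $xy$ with $x\in X$ and $y\notin X$. Its \emph{tail} is $x$, and its \emph{target} is the piece of $y$. Different tasks have different tails and different targets. A task is removed only when an ear ending in its tail is added. If there is no task and $X\ne V(B)$, we make any edge leaving $X$ a dummy task.

Every other task is created together with the ear that contains its tail $x$. At that moment, $x$ lies on a cycle of its piece and has degree two in $K_B$. So $K_B-x$ is connected, and it stays connected because ears have distinct ends. The ear that removes the task therefore makes $x$ active on its cycle. No task is left at the end, so we may count on this when we bound the surplus.

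Let $\tau$ be the number of tasks. We maintain that
\begin{equation}\label{eq:inv}
\text{the pieces added so far have total surplus at least }\max\{0,(\tau-1)/2\}.
\end{equation}
Creating a dummy task preserves this.

Pick a task, and let $x$ be its tail. Call the targets of the other tasks \emph{foreign}. We construct an ear that starts at $x$. It may contain a foreign target only as its last piece, and then its last edge must be the task of that target. Adding the ear removes the chosen task and, if a foreign target is used, its task as well.

\medskip\noindent\emph{Step 1: an initial ear.}
Delete $X$ and the foreign targets from $B$, and take the component that contains the chosen target. Add a vertex $t$ adjacent to those vertices of the component that have a neighbor in $X-x$ or in a foreign target. Call this graph $\Gamma$. It is connected because $B-x$ is.

Some neighbor $v$ of $x$ in $\Gamma-t$ is not a cut vertex of $\Gamma$. This is clear if $\Gamma$ has no cut vertex. Otherwise, since $t$ is not a cut vertex, some end block of $\Gamma$ avoids $t$. One of its non-cut vertices is adjacent to $x$, as otherwise its cut vertex would separate $B$.

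Let $P$ be the piece of $v$. If $P$ is a point, take a path from $v$ to $t$ in $\Gamma$. Otherwise take a shortest path from $P-v$ to $t$ in $\Gamma-v$. After skipping repeated pieces, this gives an ear with $e_0=xv$ and $P_1=P$. We mark $P$.

We now rule out (E1) and (E2). If $P$ is an even cycle with antipodal ports, let $W$ be the set of its non-port vertices. If $P$ is a kite and neither tip is a port, let $W$ be the set of its tips. Suppose that we are in one of these cases and that some $w\in W$ has a neighbor $y$ outside $P$.
\begin{itemize}
\item If $y=x$, replace $e_0$ by $xw$.
\item If $y$ lies in $X-x$ or in a foreign target, or is connected to $t$ in $\Gamma-P$, let the ear leave $P$ by $wy$ and continue from there.
\item Otherwise, \emph{propose} $wy$ as a new task. Its target is not foreign, is not on the ear, and is adjacent to no piece of the ear except $P$.
\end{itemize}
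In each case, neither (E1) nor (E2) can occur for $P$.

\medskip\noindent\emph{Step 2: triangles.}
Consider the triangles on the ear that are not foreign targets. Call such a triangle \emph{pinched} if its two ports coincide, and \emph{split} otherwise. Every pinched triangle $T$ has a contact other than its port. Choose an edge $g_T$ that leaves $T$ at such a contact. We apply the following moves as long as possible, choosing the edges $g_T$ anew after each move.
\begin{enumerate}[(i)]
\item Suppose that $g_T$ ends in $X$, in a foreign target, or in a piece of the ear. Reroute the ear along $g_T$ and drop the bypassed part. If $g_T$ ends in $x$, it becomes the first edge. If it ends in $X-x$ or in a foreign target, the ear finishes there.

Now $T$ is split. Only the piece at the other end of $g_T$ can become newly pinched. If it does, at least one piece was bypassed, because otherwise $g_T$ and the edge it replaces would contradict \eqref{eq:tri}.
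\item Suppose that (i) does not apply and that $g_T,g_{T'}$ end in the same piece $A$ for some $T\ne T'$. Replace the part of the ear between $T$ and $T'$ by $g_T,A,g_{T'}$. Two triangles become split, and at most one pinched triangle appears.
\end{enumerate}
Each move lowers the number of pinched triangles, or keeps it and shortens the ear. So there are only polynomially many moves. At the end, the edges $g_T$ lead to distinct pieces that are neither foreign nor on the ear. We make them new tasks.

If the ear contains a split triangle, we move the mark to one and discard the proposed task. This is always the case after a move. Otherwise the ear is the one from Step 1, and we create the proposed task if there is one.

Let $\tau'$ be the new number of tasks. By Lemma~\ref{lem:surplus}, each pinched triangle creates one task and has surplus at least $\frac12$. A foreign target removes one task and has surplus at least $-\frac12$. The marked piece has surplus at least $-\frac12$, and at least $0$ if it creates a task. All other pieces have nonnegative surplus. Since the chosen task is removed, the total surplus is at least $(\tau'-1)/2$. This proves \eqref{eq:inv}, unless $\tau'=0$, the marked piece may be of type (E3), and no unmarked triangle is split.

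\medskip\noindent\emph{Step 3: the last task.}
In this remaining case, the marked piece is an odd cycle $C$ with at least three contacts. The ear has no other triangle, except possibly a foreign target. No foreign target lies off the ear. Call a vertex of $C$ \emph{quiet} if all its neighbors are in $X$ or on the ear. No edge added with a later ear can be incident to a quiet vertex.

If some non-port vertex is not quiet, we create a task there. Otherwise, let $w$ be a contact that is not a port, and let $g$ be an edge leaving $C$ at $w$. If a port is quiet, we add $g$, which makes $C$ a tripod. If neither port is quiet, we reroute the ear along $g$ as in move (i). Then $w$ replaces one port. We create a task from the former port to a neighbor that is neither in $X$ nor on the old ear.

In all three cases, $C$ gets a third active vertex and has nonnegative surplus. The count at the end of Step 2 now gives \eqref{eq:inv}.
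\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Choose the ears by Lemma~\ref{lem:ears}. Connect every closed root piece $P$ at price at most $b(P)-2+\pi(P)$. This is possible by Lemmas~\ref{lem:cycle} and~\ref{lem:knot}, because a root triangle is either a whole block or made active by the first ear. Declared pairs with the same center are disjoint, so Lemma~\ref{lem:sample} applies. Each outcome $Z$ gives an even multi-edge set $F$ of $G$.

We claim that $F$ connects every client to a depot or to a lonely top vertex. We go through the top vertices first and then through the blocks from the top down. Within a block we take the ears in order, and each ear from its ends towards its marked piece. The far end of an owned edge has then been treated before its owner. So the claim holds for lonely points, twigs and closed non-root pieces. It holds for closed root pieces because $r_B$ has been treated earlier.

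It remains to consider a component $R$ of the subgraph of $S^\circ$ induced by the anchored clients. We treat all of $R$ when it is first met, which happens at a top vertex or in one piece. Every further vertex of $R$ lies on the root pass of its home block, so it belongs to $Y$ and its edge $f_v$ is secured. Start at any vertex of $R$ and follow the edges $f_v$ as long as they lie in $F$. We end at a depot, at a vertex of a closed piece that has just been treated, or at a vertex whose paired-off ear edge is in $F$. This proves the claim.

We therefore charge the price $3$ for each lonely top vertex. Then $\frac32\,\mathbb E[\cost(F)]$ is at most the sum of these charges, of $|S^\circ|+|Y|$, of all budgets, and of $b(P)-2+\pi(P)$ over the closed root pieces. Every client is in $Y$, is lonely, or lies on a closed piece of its home block, and these cases are exclusive. Hence the sum equals $\Psi(S,M)+\pi(S)$. We return the best outcome in the support of the distribution.
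\end{proof}

\section{A $25/18$-Approximation for Graphic Multi-Depot TSP}

By Theorem~\ref{thm:complete}, we need an even set for which $\Psi+\pi$ is small. We replace this quantity by a weight that can be minimized by matching techniques. Then we compare the minimum weight with $\OPT$.

\subsection{Description of the Algorithm}

Whether a cycle is bad depends only on $G$ and the top vertices. The inner vertices of a side, if there are any, form a component of the block minus the two poles. So all bad cycles can be listed in polynomial time. A side is \emph{plain} if it has no chord. A bad cycle is \emph{outer} if neither of its poles is an inner vertex of a side of a bad cycle.

\begin{lemma}\label{lem:outer}
A bad cycle that is not outer is the triangle of a short chord in a side of an outer bad cycle. If this side has length three, it has only one chord.
\end{lemma}

\begin{proof}
Let a pole $y$ of the bad cycle $C'$ be an inner vertex of a side of the bad cycle $C$, and let $z,u$ be the poles of $C$. As $y$ has degree at least three in the block $B$, this side has a chord. So both sides of $C$ have inner vertices, and each of $z,u$ has neighbors in three components of $B-\{z,u\}$. If $C'$ contained both $z$ and $u$, it would meet at most two of these components and would have the three contacts $z,u,y$. Hence $C'$ lies within the side of $y$ and misses a pole, so it is the triangle of a short chord. In a side of length three with two chords, both triangles have three contacts. Finally, $C$ is not a triangle, so it is outer by what we have just shown.
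\end{proof}

We call the cycles in Lemma~\ref{lem:outer} \emph{inner triangles}. A \emph{bundle} consists of all outer bad cycles with the same two poles. No pole of a bundle is an inner vertex of a side. It follows that different bundles have disjoint sets of inner vertices. Every bundle has a plain side with an inner vertex.

Fix a linear order on $V$. We define weighted \emph{classes} of edges at some vertices, and add some parallel edges to $G$.
\begin{enumerate}[(a)]
\item At each pole of a bundle, the edges of $G$ to the inner vertices of the bundle and to the other pole form a class of weight $\frac14$.
\item At each pole of a bundle, the first edges of the plain sides with at least two inner vertices form a class of weight $\frac14$.
\item Suppose that a bundle with poles $z<u$ has at least two sides of the form $z,x,u$. At $u$, their edges $ux$ form a class of weight $\frac12$. For each such $x$ we add a \emph{bypass} edge parallel to $ux$. It lies in no class at $u$. At $x$, it forms a class of weight $\frac12$ together with $zx$.
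\item At each pole of an inner triangle, the two triangle edges form a class. If both poles are inner vertices of the surrounding side, both weights are $\frac14$. Otherwise the weight is $\frac16$ at the inner vertex and $\frac1{12}$ at the pole of the bundle.
\item In a block that is a triangle, the two edges at each vertex form a class of weight $\frac16$.
\end{enumerate}
The classes at any vertex form a laminar family. The classes containing two given edges at a vertex have total weight at most $\frac34$.

A \emph{labeled set} is an even edge set $S$ of the extended graph in which the edge ends at clients are labeled \emph{main} or \emph{spare}. We require for each client that all its ends outside its home block are main, that at most two ends in its home block are main, and that the number of its spare ends is even. The \emph{weight} of a labeled set is
\[
w(S)=n+|S|+\sigma(S)+\upsilon(S)+\beta(S).
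\]
Here $\sigma(S)$ counts the clients with no main end in their home block, including all top vertices, and $\upsilon(S)$ counts the clients with no main end at all. The \emph{surcharge} $\beta(S)$ consists of $\frac14$ for each spare end, $\frac14$ for each bypass edge, and the weight of each class that contains two main ends.

\begin{lemma}\label{lem:ip}
A labeled set of minimum weight can be computed in polynomial time.
\end{lemma}

\begin{proof}
We use the theorem of Edmonds and Johnson \cite{EJ}; see also \cite[Chapter~36]{Schrijver}. It states that a linear function can be minimized in polynomial time over the integer solutions of $Ax=b$, $l\le x\le u$, if $A$ is an integer matrix and the absolute values in each column sum to at most two.

Take a binary variable for every edge. At each client end, write it as the sum of a main and a spare variable. The classes at a client, the set of its edges in its home block, and the set of all its edges form a laminar family. For each member, introduce a variable that counts its main ends. Define it as the sum of the variables of its maximal proper members and of its remaining main variables. Each parity condition, including those at depots, says that a sum equals twice a new variable.

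Every column then satisfies the condition above, and the remaining requirements are bounds on variables. The weight is a sum of linear terms and of convex terms of the forms $\max\{0,x-1\}$ and $\max\{0,1-x\}$ with nonnegative coefficients. It becomes linear when each such variable $x$ is replaced by a sum of binary variables.
\end{proof}

The algorithm is as follows.
\begin{enumerate}
\item Compute a labeled set of minimum weight.
\item Remove its bypass edges by Lemma~\ref{lem:realize} below.
\item Apply Theorem~\ref{thm:complete}, and attach the components without a depot by doubled edges of $G$.
\end{enumerate}

\subsection{Analysis}

We first show that the weight bounds the quantity in Theorem~\ref{thm:complete}.

\begin{lemma}\label{lem:realize}
From a labeled set of minimum weight $w^*$, one can compute in polynomial time a spanning subgraph of $G$ with top vertices, an even set $S$ and disjoint twigs $M$ such that $\Psi(S,M)+\pi(S)\le w^*$ in this subgraph.
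\end{lemma}

\begin{proof}
Every client with an edge in its home block has a main end there. Otherwise, making two spare ends main would save at least $\frac32$ and cost at most $\frac34$. So $\sigma$ counts the single clients and $\upsilon$ the isolated ones. A client with exactly two edges in its home block has two main ends there. We attribute the surcharge of a bypass edge to its pole, and every other surcharge to the vertex where it arises.

View the labeled set as a multi-edge set $S$ of $G$. An edge is doubled if it is used together with its bypass. We regard such an edge as a cycle of length two.

\medskip\noindent\emph{Removing doubled edges.}
As long as some doubled edge is not a whole piece, delete both of its copies. At most one of its ends becomes single, so $|S|+\sigma+\upsilon$ does not increase. Every lonely client is isolated or is the vertex $r_B$ of a closed root piece. Hence we now have
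\[
\Psi(S,\emptyset)\le n+|S|+\sigma+\upsilon\le w^*-\beta,
\]
where $\beta$ is the original surcharge.

Process the remaining doubled edges $ux$ in increasing order of the pole $u$. Let $z<u$ be the other pole of the bundle. By the choice of the order, $z$ is no longer on a doubled edge. Let $z,x',u$ be a second side. Then $ux'\notin S$, and there are three cases.
\begin{enumerate}[(1)]
\item $zx'\in S$. Replace $zx'$ and the doubled edge by the path $z,x,u,x'$. This extends a pass and does not change $\Psi$.
\item $x'$ is lonely. Replace the doubled edge by the $4$-cycle $z,x,u,x'$. Then $|S|$ grows by two, and $x'$ is no longer lonely, so $\Psi$ does not increase. If $z$ was a point, the $4$-cycle is a new piece, with defect at most $1$. In that case $z$ is no longer single. This lowers $\Psi$ by at least $1$, even if a twig at $z$ has to be dropped from $M$, and so pays for the defect.
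\item $x'$ is single and anchored. Delete $zx'$ and $ux'$ from the graph, and make $x'$ a top vertex. This lowers $\Psi$ by $1$. The block stays $2$-connected, since $z$ and $u$ are still joined through $x$ and through the component of $r_B$. Remove the doubled edge from $S$, which lowers $|S|$ by $2$. If $u$ and $x$ are now both lonely, add $ux$ to $M$. The two new single clients then add at most $3$ to $\Psi$.
\end{enumerate}
In case (3), $x$ remains a point adjacent to $z$ and $u$. So the deletion does not change the contacts of any piece.

\medskip\noindent\emph{Paying for the defects.}
It remains to show that $\beta$ covers all other defects. A triangle that is a whole block has paid $3\cdot\frac16$. The other pieces with a defect are non-root pieces, so we may use for each of them the surcharges of its vertices in their home block.

Consider a bad cycle that was not created in case (2). Suppose first that none of its vertices lost a doubled edge, so that all its ends were main.
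\begin{itemize}
\item An outer odd cycle has paid at least $\frac14$ at each pole, for class (a) or for a bypass.
\item An even cycle of length at least six has paid $\frac12$ at each pole.
\item A $4$-cycle has paid $\frac14$ at $z$. In addition, it has paid either $\frac34$ at $u$, or $\frac14$ for a bypass and $\frac12$ at its other end.
\item An inner triangle has paid $\frac14+\frac14$ or $\frac16+(\frac1{12}+\frac14)$.
\end{itemize}
A vertex of the cycle that did lose a doubled edge is a pole of a bundle. It has paid for two spare ends and a bypass, that is, $\frac34$. This is at least its share in the list above.

Case (2) attaches $4$-cycles at single vertices only. So a knot that is not a cactus contains a knot $P$ that is not a cactus and consists of edges of the labeled set. We have $\sum_v(\deg_P(v)-2)\ge4$, so at least four spare ends have been paid for.

Finally, consider a kite with defect $\frac12$. If it was not created in case (2), its vertex of degree four has paid for two spare ends. Otherwise it consists of a triangle $z,y,y'$ and the $4$-cycle $z,x,u,x'$. Neither tip is a contact and $z$ is not a cut vertex of the block, so we may assume that $y'$ is adjacent to $u$. Then $z,y,y',u,x$ is a bad cycle of the same bundle, and both triangle edges at $z$ lie in class (a). Hence $z$ has paid at least $\frac14$, and $u$ has paid $\frac14$ for the bypass.
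\end{proof}

Fix an optimal solution, and let $H$ be the set of edges that it uses an odd number of times. Then $H$ is even. Every other edge of the solution is used at least twice, so $\cost(H)\le\OPT$. From now on, all pieces are taken with respect to $H$.

Let $\sigma$ be the number of single clients, $p$ the number of non-root pieces that are not points, and $c$ the number of closed pieces. Let $d(v)$ be the number of edges of $H$ at $v$ in its home block. Put $h(v)=\lfloor(d(v)-1)/2\rfloor$, and $h(v)=0$ if $v$ is single.

\begin{lemma}\label{lem:lower}
It holds that $\cost(H)\ge n+\sigma+p+c+\sum_{v\in N}h(v)$.
\end{lemma}

\begin{proof}
The subgraph of $H$ induced by $N$ has one component for each top vertex and one for each non-root piece, so it has $q=\sigma+p$ components. It has $n-q+\sum_P\mu(P)$ edges, where $\mu(P)=|E(P)|-|V(P)|+1$.

Let $o(P)$ be the number of odd-degree vertices of $P$. Form a graph on the passes and the clients by joining each pass to its odd-degree vertices. For every edge of $H$ from a client to a depot, attach a leaf to that client. This graph is a forest because the blocks form a forest. All its nodes except the attached leaves have even degree.

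Consider one of the $q$ components. If it has no edge to a depot, it contains no pass and adds $2$ to $\cost(H)$. Otherwise, counting leaves shows that it has at least $2+\sum(o(P)-2)$ edges to depots, where the sum runs over its passes. Therefore
\[
\cost(H)\ge n+q+\sum_P\mu(P)+\sum_{P\text{ pass}}(o(P)-2).
\]
For a piece other than a point, $\sum_{v\in V(P)}\lfloor(\deg_P(v)-1)/2\rfloor=\mu(P)-1+o(P)/2$. This equals $\mu(P)-1$ for a closed piece, and it is at most $\mu(P)+o(P)-2$ for a pass. The claim follows.
\end{proof}

Let $n'$ be the number of clients that lie on a bad cycle or whose home block is a triangle.

\begin{lemma}\label{lem:weight}
The minimum weight satisfies $w^*\le2\,\OPT+n'/12$.
\end{lemma}

\begin{proof}
We turn $H$ into a labeled set. In its home block, a client $v$ that is not single gets one main end if $d(v)$ is odd. Otherwise it gets two, chosen to minimize its surcharge. Suppose that both main ends at a pole $u$ lie in a class (c), and that one of these edges $ux$ has $zx\notin H$. Then we replace this edge by its bypass.

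Since $|H|+\upsilon\le\cost(H)$, Lemma~\ref{lem:lower} shows that it is enough to prove
\[
\beta\le p+c+\sum_v h(v)+n'/12 .
\]
So each piece counted by $p$ has one unit to spend, and each closed piece has a separate unit. Each client counted by $n'$ has a \emph{credit} of $\frac1{12}$. The spare ends at $v$ cost $h(v)/2$, which leaves $v$ with a further $h(v)/2$.

\medskip\noindent\emph{Classes (e).}
If $H$ contains the whole triangle, its unit as a closed piece pays. Otherwise at most one class is charged, and the credits of the two vertices other than $r_B$ pay for it.

\medskip\noindent\emph{Classes (d).}
By the choice of the main ends, such a class is charged only if its vertex has no other edge of $H$ in the block. So if both classes of an inner triangle are charged, the triangle is a closed piece and its unit pays. The remaining charges in a side are at most $\frac16$ if the side has one inner triangle and this triangle contains a pole of the bundle. They are at most $\frac14$ if it has one inner triangle without such a pole, and at most $\frac16+\frac1{12}$ if it has two inner triangles. In these cases the side has at least two, three and three inner vertices, respectively, and their credits pay.

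\medskip\noindent\emph{Classes (a)--(c) and bypass edges.}
Only poles of bundles are charged here. Call a pole \emph{trapped} in a bundle if it has edges of $H$ in its home block and all of them lie in its class (a) of that bundle. A pole that is not trapped pays nothing. A trapped pole pays at most $\frac14$, with two exceptions. It pays $\frac12$ if both main ends lie in class (b). It pays $\frac34$ if both lie in class (c) and $H$ contains the two corresponding sides completely.

Suppose that both poles of a bundle are trapped in it. Together they pay at most $\frac54$. The piece of either pole lies within the bundle, so it is counted by $p$. We use the unit of one such piece, the credits of the two poles, and the credit of an inner vertex of a plain side.

Now suppose that exactly one pole $s$ of a bundle is trapped in it, and let $t$ be the other pole. Let $d_s$ be the number of edges of $H$ in the class (a) of this bundle at $t$. We spend the credit of $s$ and the credits of the inner vertices of plain sides. For the charges $\frac14$, $\frac12$ and $\frac34$, there are at least one, four and two such inner vertices, respectively. So the remaining \emph{debt} is at most $\frac1{12}$, $\frac1{12}$ and $\frac12$. In the last case, $d_s\ge2$.

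If $d_s=0$, the piece of $s$ consists of $s$ and inner vertices of the bundle. It is counted by $p$ and pays the debt.

All other debts are passed to the respective pole $t$. Such a pole is not trapped in any bundle, so its credit is unspent. Let $d^*\le d(t)$ be the sum of the numbers $d_s$ over the debts passed to $t$. A debt is at most $\frac1{12}$ if $d_s=1$, and at most $\frac12$ otherwise. Hence these debts sum to at most
\[
\frac1{12}+\frac12\Bigl\lfloor\frac{d^*}2\Bigr\rfloor .
\]
If $d^*<d(t)$, this is at most $\frac1{12}+h(t)/2$, and $t$ pays. If $d^*=d(t)$, at most $\frac12$ more is needed. In that case the piece of $t$ lies within the bundles that passed their debts to $t$. It is counted by $p$ and pays the rest.

No piece counted by $p$ pays twice. A piece used in the last way contains exactly one pole that is not trapped. A piece used in one of the two earlier ways lies within a single bundle, and all poles that it contains are trapped in that bundle.
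\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:43}]
All steps of the algorithm are deterministic and run in polynomial time. By Theorem~\ref{thm:complete} and Lemmas~\ref{lem:realize} and~\ref{lem:weight}, it returns a feasible solution of size at most
\[
\frac23\,w^*\le\frac43\,\OPT+\frac{n'}{18}.
\]
Lemma~\ref{lem:lower} gives $n'\le n\le\OPT$, which proves Theorem~\ref{thm:main}. Every bad cycle and every triangle block contains a vertex of degree two in its block. So $n'=0$ under the assumption of Theorem~\ref{thm:43}.
\end{proof}

\end{document}
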